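\documentclass[12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{mathptmx}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\kk}{\Bbbk}
\newcommand{\Bw}{{\textstyle\bigwedge}}
\newcommand{\seg}[1]{\langle #1\rangle}
\newcommand{\ff}{\mathbf f}
\newcommand{\cc}{\mathbf c}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathcal B}
\newcommand{\tr}{{\mathsf T}}

\begin{document}

\title{Relations between minors and the Hodge star}
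\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13A50, 14M12, 14L30}
\keywords{Relations of minors; Hodge star; Skew Howe duality}

\begin{abstract}
Bruns, Conca and Varbaro determined the quadratic relations between the
$t$-minors of a generic matrix and found two series of minimal cubic relations.
We give a short proof of their theorem: a permutation of the minors preserves
the space of quadratic relations, but turns each of the cubics into a polynomial
that does not vanish at the identity matrix. For $t\ge4$ the argument produces
further minimal cubics, so their conjectured list of generators is incomplete.
By a separate argument we show that the enlarged list generates the ideal of
relations for every $t$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be an $m\times n$ matrix of indeterminates over a field $\kk$ of
characteristic $0$, and let $J_t$ be the ideal of polynomial relations between
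its $t$-minors. For maximal minors $J_t$ is the ideal of a Grassmannian, and
quadrics generate it. For smaller minors they need not. Writing $[ij|pq]$ for
the minor with rows $i,j$ and columns $p,q$, one has the relation
\begin{equation}\label{first}
\det\begin{pmatrix}
[12|12]&[12|13]&[12|14]\\
[13|12]&[13|13]&[13|14]\\
[23|12]&[23|13]&[23|14]
\end{pmatrix}=0,
\end{equation}
due to Bruns (see \cite{BCV}), which is not a consequence of quadratic ones.

Here is a way to see this. In every $2$-minor of a $4\times4$ matrix, replace
the row pair $14$ by $23$ and the row pair $23$ by $14$. This substitution fixes
the Pl\"ucker quadric
\[
[12|12][34|12]-[13|12][24|12]+[14|12][23|12],
\]
and in fact it maps the space of quadratic relations to itself. But it turns
\eqref{first} into a determinant whose value at the identity matrix is $1$. So
\eqref{first} cannot lie in the ideal generated by the quadratic relations. We
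will see that this argument works for every $t$.

The main result of Bruns, Conca and Varbaro \cite[Section 2]{BCV} describes all
quadratic relations and two series of minimal cubic relations, called even and
odd, as representations of $\GL_m\times\GL_n$, together with their highest
weight vectors. Their proof examines the predecessors of a pair of diagrams. It
uses the decomposition of the algebra of minors by De Concini, Eisenbud and
Procesi and a passage to the tensor algebra. For the odd series it also uses a
formula in Young symmetrizers and the action of a larger group.

Our proof needs only highest weight theory and Pieri's formula, and it treats
both series at once. It is given in Section \ref{QC}, after three lemmas in
Section \ref{Rep}. The quadrics are found as in \cite{BCV}. The new step is
Theorem \ref{main}, which gives a minimal cubic $\cc_{a,b}$ whenever
\[
1\le a\le b,\qquad a+b\le t.
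\]
The even series is the case $b=a$, and the odd series is the case $b=a+1$. The
other pairs appear from $t=4$ on, and they disprove
\cite[Conjecture 2.12]{BCV}, according to which the quadrics and the two series
generate $J_t$.

Section \ref{Upper} is not needed for any of this. There we prove that the
quadrics, the cubics $\cc_{a,b}$ and their mirror images generate $J_t$ as a
$\GL_m\times\GL_n$-stable ideal, for all $t,m,n$. For $t=2$ this is a theorem
of Huang, Perlman, Polini, Raicu and Sammartano \cite{HPPRS}, whose proof uses
Koszul homology and the Kempf--Weyman technique, and takes the degrees up to $4$
from \cite{BCV}. We also recover the cases verified by computer in
\cite[Section 3]{BCV}. The regularity formula that serves those computations is
neither used nor reproved here.

Our method has several precedents. In \cite[Remark 2.13(a)]{BCV} it is observed
that, for the $2$-minors of a $3\times4$ matrix, an automorphism carries $J_2$
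to the other component of the ideal of quadrics. Bruns and Varbaro \cite{BrVa}
use the duality of exterior powers to compare multiplicities in plethysms.
Millson and Toledano Laredo \cite{MTL} exploit, for a different purpose, the
fact that the Chevalley involution fixes the Casimir operators of all root
subalgebras, which is a counterpart of the invariance of the quadrics. Their
theorem on $\mathfrak{sl}_3$ is the model for Lemma \ref{cycles}.

\section{The representation theoretic tools}\label{Rep}

\subsection{Notation}

We keep most of the notation of \cite{BCV}, but do not assume $m\le n$. Let
$V=\kk^m$ and $W=\kk^n$, with standard basis vectors $e_i$, and let
$G=\GL(V)\times\GL(W)$. Put $\seg r=\{1,\dots,r\}$. For a set $I$ of indices,
$e_I$ is the exterior product of the $e_i$, $i\in I$, in increasing order. For
disjoint sets $A,B,\dots$ the sign $(-1)^{A,B,\dots}$ is defined by
$e_A\wedge e_B\wedge\cdots=(-1)^{A,B,\dots}e_{A\cup B\cup\cdots}$.

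The polynomial ring
\[
S_t=S_t(m,n)=\Sym\bigl(\Bw^tV\otimes\Bw^tW\bigr)
\]
has the variables $[I|K]=e_I\otimes e_K$. The homomorphism $\pi:S_t\to\kk[X]$
that sends $[I|K]$ to the corresponding minor has the $G$-stable kernel $J_t$.
(In \cite{BCV} one finds $W^*$ in place of $W$, which only twists the action of
$\GL(W)$ by inverse transposition.) A relation is \emph{minimal} if it is not in
$(S_t)_1J_t$, and a submodule of $J_t$ is \emph{minimal} if it injects into
$J_t/(S_t)_1J_t$. An irreducible submodule is minimal as soon as it contains one
minimal relation. The \emph{mirror image} of a relation arises by exchanging
rows and columns.

Let $T_d(V)=(\Bw^tV)^{\otimes d}$, with the bilinear form $(\,,\,)$ for which
the tensors $e_{I_1}\otimes\dots\otimes e_{I_d}$ are orthonormal. We extend the
bracket bilinearly to $T_d(V)\times T_d(W)$ by
\[
[e_{I_1}\otimes\dots\otimes e_{I_d}\,|\,e_{K_1}\otimes\dots\otimes e_{K_d}]
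=[I_1|K_1]\cdots[I_d|K_d].
\]
Thus $(S_t)_d$ is the quotient of $T_d(V)\otimes T_d(W)$ by the simultaneous
action of the symmetric group $\Sigma_d$.

Let $D_i$ be the matrix unit that sends $e_{i+1}$ to $e_i$, acting as an element
of the Lie algebra. A \emph{highest weight vector} is a nonzero weight vector
killed by all $D_i$, or equivalently fixed by all upper unitriangular matrices.
It has \emph{shape} $\lambda=(\lambda_1\ge\dots\ge\lambda_d\ge0)$ if its weight
is that of $e_{\seg{\lambda_1}}\otimes\dots\otimes e_{\seg{\lambda_d}}$. It then
generates the irreducible module $L_\lambda V$; we set $L_\lambda V=0$ if
$\lambda_1>m$. The $G$-module $L_\gamma V\otimes L_\lambda W$ has
\emph{bi-shape} $(\gamma|\lambda)$.

A partition $\lambda$ of $td$ with at most $d$ parts is
\emph{$(t,d)$-admissible}. Its \emph{predecessors} are the $(t,d-1)$-admissible
partitions $\alpha$ with $\lambda_i\ge\alpha_i\ge\lambda_{i+1}$ for all $i<d$.
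Let $M_\lambda\subseteq T_d(\kk^r)$ consist of $0$ and the highest weight
vectors of shape $\lambda$. These involve only indices $\le\lambda_1$, so
$M_\lambda$ is independent of $r\ge\lambda_1$. It is a $\Sigma_d$-module with a
basis of rational vectors. Pieri's formula \cite[Corollary 2.3.5]{We} gives
\begin{equation}\label{pieri}
T_d(V)\cong\bigoplus_{\lambda}L_\lambda V\otimes M_\lambda,\qquad
\dim M_\lambda=\sum_{\alpha}\dim M_\alpha,
\end{equation}
where $\lambda$ is $(t,d)$-admissible and $\alpha$ runs through its
predecessors.

\subsection{Recognizing relations}

By the definition of minors, the value of $\pi[v|w]$ at an $m\times n$ matrix
$Y$ over $\kk$ is
\begin{equation}\label{value}
\pi[v|w](Y)=(v,Yw),
\end{equation}
where $Y$ acts on $T_d(W)$ by $(\Bw^tY)^{\otimes d}$.

\begin{lemma}\label{test}
Let $v\in T_d(V)$ and $w\in T_d(W)$ be highest weight vectors.
\begin{itemize}
\item[(i)] If their shapes differ, then $[v|w]\in J_t$.
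\item[(ii)] If $v=w$ and the coefficients of $w$ are rational, then
$[w|w]\notin J_t$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A general $Y$ factors as $L\Delta U$, with $L$ lower unitriangular, $\Delta$
diagonal of size $m\times n$, and $U$ upper unitriangular. Then
$(v,Yw)=(L^\tr v,\Delta Uw)=(v,\Delta w)$. This is $0$, since no basis tensor
occurs in both $v$ and $\Delta w$.

(ii) For $Y=(\delta_{ij})$ the value is $(w,w)$, a sum of rational squares that
are not all $0$.
\end{proof}

\begin{lemma}\label{size}
Let $m'\le m$ and $n'\le n$. An element of $S_t(m',n')$ is a minimal relation
there if and only if it is one in $S_t(m,n)$.
\end{lemma}

\begin{proof}
The inclusion $S_t(m',n')\subseteq S_t(m,n)$ has a retraction that kills all
other variables; it corresponds to setting the additional entries of $X$ equal
to $0$. Both maps send $J_t$ into $J_t$, and hence $(S_t)_1J_t$ into
$(S_t)_1J_t$.
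\end{proof}

\subsection{The star}

Let $m=2t$. For a $t$-subset $I$ of $\seg{2t}$ and a $(t,d)$-admissible
$\lambda$ with $\lambda_1\le2t$ put
\[
I^\star=\{2t+1-i:\ i\in\seg{2t}\setminus I\},\qquad
\lambda^\star=(2t-\lambda_d,\dots,2t-\lambda_1).
\]
The involution $\star e_I=e_{I^\star}$ of $\Bw^tV$ is, up to signs, the Hodge
star followed by the reversal of the basis. We let it act on each factor of
$T_d(V)$, and define an automorphism $\theta$ of $S_t$ by
\[
\theta[I|K]=[I^\star|K],\qquad\text{so that}\qquad\theta[v|w]=[\star v|w].
\]

\begin{lemma}\label{star}
One has $\star M_\lambda=M_{\lambda^\star}$, and $\theta$ maps every irreducible
submodule of $(S_t)_d$ of bi-shape $(\gamma|\lambda)$ onto one of bi-shape
$(\gamma^\star|\lambda)$.
\end{lemma}

\begin{proof}
If $i+1\in I$ and $i\notin I$, then $D_ie_I$ arises from $e_I$ by changing the
index $i+1$ to $i$; otherwise $D_ie_I=0$. On $I^\star$ this condition reads
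$2t-i+1\in I^\star$ and $2t-i\notin I^\star$, and the change is from $2t-i+1$ to
$2t-i$. Hence
\[
\star D_i=D_{2t-i}\star\qquad\text{and, by transposition,}\qquad
\star D_i^\tr=D_{2t-i}^\tr\star .
\]
The $D_i$ and $D_i^\tr$ generate $\mathfrak{sl}(V)$, and $\theta$ commutes with
$\GL(W)$. So $\star$ and $\theta$ carry highest weight vectors to highest weight
vectors, and irreducible submodules to irreducible submodules. Finally, the
weight $(\mu_1,\dots,\mu_{2t})$ goes to $(d-\mu_{2t},\dots,d-\mu_1)$, and this
turns the shape $\lambda$ into $\lambda^\star$.
\end{proof}

\section{The minimal relations}\label{QC}

\subsection{Quadrics}

The $(t,2)$-admissible partitions are $\tau_u=(t+u,t-u)$, $0\le u\le t$, and
$\dim M_{\tau_u}=1$ by \eqref{pieri}. Comultiplication followed by
multiplication gives an equivariant map
\[
\Bw^{t-u}\otimes\Bw^{t+u}\to\Bw^{t-u}\otimes\Bw^u\otimes\Bw^t\to
\Bw^t\otimes\Bw^t .
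\]
Up to sign it sends the highest weight vector $e_{\seg{t-u}}\otimes
e_{\seg{t+u}}$ to
\[
w_u=\sum_{A,B}(-1)^{A,B}(e_{\seg{t-u}}\wedge e_A)\otimes(e_{\seg{t-u}}\wedge
e_B),
\]
where $(A,B)$ runs through the splittings of $\{t-u+1,\dots,t+u\}$ into two sets
of size $u$. So $w_u$ spans $M_{\tau_u}$.

\begin{prop}\label{quadrics}
One has $(J_t)_1=0$ and
\[
(J_t)_2=\bigoplus_{u+v\text{ even},\ u\ne v}L_{\tau_u}V\otimes L_{\tau_v}W,
\]
with highest weight vectors $\ff_{u,v}=[w_u|w_v]$. The summands of $(S_t)_2$
with $u=v$ form a complement.
\end{prop}

\begin{proof}
The $t$-minors are linearly independent. Exchanging the two tensor factors
multiplies $w_u$ by $(-1)^u$. Hence $(S_t)_2$ is the multiplicity free sum of
the modules $L_{\tau_u}V\otimes L_{\tau_v}W$ with $u+v$ even, and Lemma
\ref{test} says which of them lie in $J_t$.
\end{proof}

\subsection{Cubics}

For $1\le a\le b$ with $a+b\le t$ set
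\[
\lambda_{a,b}=(t+a+b,\ t-a,\ t-b),\qquad
\gamma_{a,b}=\lambda_{a,b}^\star=(t+b,\ t+a,\ t-a-b).
\]
These partitions differ, since $a\ge1$. As before we have an equivariant map
\[
\Bw^{t-a}\otimes\Bw^{t-b}\otimes\Bw^{t+a+b}\to
\Bw^{t-a}\otimes\Bw^{t-b}\otimes\bigl(\Bw^a\otimes\Bw^b\otimes\Bw^t\bigr)\to
\Bw^t\otimes\Bw^t\otimes\Bw^t .
\]
It sends $e_{\seg{t-a}}\otimes e_{\seg{t-b}}\otimes e_{\seg{t+a+b}}$ to
\[
w_{a,b}=\sum_{A,B,C}(-1)^{A,B,C}\,e_{\bar A}\otimes e_{\bar B}\otimes e_C,
\qquad \bar A=\seg{t-a}\cup A,\quad \bar B=\seg{t-b}\cup B .
\]
Here $(A,B,C)$ runs through the splittings of $\seg{t+a+b}$ into sets of sizes
$a,b,t$ such that $A$ avoids $\seg{t-a}$ and $B$ avoids $\seg{t-b}$. Such
splittings exist (take $C=\seg t$), and they give distinct basis tensors. So
$w_{a,b}$ is a highest weight vector of shape $\lambda_{a,b}$, and
$\star w_{a,b}$ is one of shape $\gamma_{a,b}$ by Lemma \ref{star}. Define
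\begin{equation}\label{cubic}
\cc_{a,b}=[\star w_{a,b}|w_{a,b}]
=\sum_{\substack{A,B,C\\A',B',C'}}(-1)^{A,B,C}(-1)^{A',B',C'}
[\bar A^\star|\bar A']\,[\bar B^\star|\bar B']\,[C^\star|C'].
\end{equation}
By its weight, $\cc_{a,b}$ lies in $S_t(t+b,t+a+b)$.

\begin{thm}\label{main}
Let $1\le a\le b$, $a+b\le t$, $m\ge t+b$ and $n\ge t+a+b$. Then $\cc_{a,b}$ is
a minimal relation. It is the highest weight vector of a minimal irreducible
submodule of $J_t$ of bi-shape $(\gamma_{a,b}|\lambda_{a,b})$.
\end{thm}

\begin{proof}
By Lemma \ref{test}(i), $\cc_{a,b}$ is a relation, and only its minimality is in
question. By Lemma \ref{size} we may assume $m=n=2t$. Since
$\tau_u^\star=\tau_u$ for all $u$, Lemma \ref{star} and Proposition
\ref{quadrics} show that $\theta$ maps $(J_t)_2$ to itself. Therefore it maps
$(S_t)_1(J_t)_2$ into $J_t$. But
\[
\theta(\cc_{a,b})=[w_{a,b}|w_{a,b}]\notin J_t
\]
by Lemma \ref{test}(ii). Hence $\cc_{a,b}\notin(S_t)_1(J_t)_2$.
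\end{proof}

\begin{example}
For $t=2$ the star exchanges $14$ and $23$ and fixes the other pairs. The vector
$w_{1,1}$ is the antisymmetrization of $e_{12}\otimes e_{13}\otimes e_{14}$, and
$\cc_{1,1}$ is $6$ times the determinant \eqref{first}.
\end{example}

\subsection{The even and odd series, and the others}

The bi-shapes of \cite[Theorems 2.4 and 2.7]{BCV} are
\begin{alignat*}{2}
(\gamma_u|\lambda_u)&=(\gamma_{u,u}|\lambda_{u,u}),&\qquad&1\le u\le\lfloor
t/2\rfloor,\\
(\rho_u|\sigma_u)&=(\gamma_{u-1,u}|\lambda_{u-1,u}),&&2\le u\le\lceil
t/2\rceil,
\end{alignat*}
under the same conditions on $m$ and $n$ as ours. So Theorem \ref{main} contains
the minimality of both series. We add that these bi-shapes determine the
relations uniquely.

For all $0\le a\le b$, the interlacing inequalities show the following.
\begin{equation}\label{pred}
\parbox{0.82\textwidth}{Whenever $(t+a+b,t-a,t-b)$ or $(t+b,t+a,t-a-b)$ is a
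partition, its predecessors are the $\tau_u$ with $a\le u\le b$.}
\end{equation}

\begin{prop}\label{unique}
In the situation of Theorem \ref{main}, let $b\le a+1$. Then
$(\gamma_{a,b}|\lambda_{a,b})$ has multiplicity $1$ in $S_t$.
\end{prop}

\begin{proof}
Put $M=M_{\lambda_{a,b}}$. The star is an isomorphism of $\Sigma_3$-modules from
$M$ to $M_{\gamma_{a,b}}$, so the multiplicity is
$\dim(M\otimes M)^{\Sigma_3}$. It is enough to show that $M$ is irreducible. By
\eqref{pieri} and \eqref{pred}, $\dim M=b-a+1$, which settles $b=a$. Let
$b=a+1$. The index $t-a$ occurs in the first factor of every term of $w_{a,b}$,
but not in the second factor of the terms with $C=\seg t$. So the $3$-cycles act
nontrivially on the plane $M$, and $M$ is irreducible.
\end{proof}

\begin{remark}
Consequently the highest weight vectors called $\mathbf g_u$ and $\mathbf h_u$
in \cite{BCV} are given, up to scalars, by \eqref{cubic} for $(a,b)=(u,u)$ and
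$(u-1,u)$. Moreover, the irreducibility of $M$ is what is called single
$\Bw^t$-type there. By \eqref{pred} and Proposition \ref{quadrics}, the only
pairs of predecessors that occur in $S_t$ are $(\tau_a|\tau_a)$ and
$(\tau_b|\tau_b)$. Thus we have also recovered that both series are shape
relations, and that the even ones are $T$-shape relations, in the terminology of
\cite{BCV}.
\end{remark}

\begin{corollary}
Conjecture 2.12 of \cite{BCV} fails whenever $t\ge4$, $m\ge t+3$ and
$n\ge t+4$.
\end{corollary}

\begin{proof}
The minimal bi-shape $(\gamma_{1,3}|\lambda_{1,3})$ belongs to neither series,
nor to their mirror images.
\end{proof}

The first instance is the bi-shape $(7,5\,|\,8,3,1)$ for the $4$-minors of a
$7\times8$ matrix. For $t\le3$ one always has $b\le a+1$, in agreement with the
computations in \cite{BCV}.

\section{No further minimal relations}\label{Upper}

In this section we show that the list is now complete.

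\begin{thm}\label{all}
For all $t,m,n$ the $G$-module $J_t/(S_t)_1J_t$ is isomorphic to
\[
\bigoplus_{\substack{0\le u,v\le t\\ u+v\text{ even},\ u\ne v}}
L_{\tau_u}V\otimes L_{\tau_v}W\ \oplus
\bigoplus_{\substack{1\le a\le b\\ a+b\le t}}
\bigl(L_{\gamma_{a,b}}V\otimes L_{\lambda_{a,b}}W\ \oplus\
L_{\lambda_{a,b}}V\otimes L_{\gamma_{a,b}}W\bigr).
\]
In particular, $J_t$ is generated in degrees $2$ and $3$.
\end{thm}

We fix a degree $d\ge3$. The plan is to bound the multiplicities in
$(S_t)_d/(S_t)_1(J_t)_{d-1}$ by Schur's lemma for a suitable algebra acting on
the spaces $M_\lambda$.

\subsection{Moving indices between the minors}

Let $\UU$ be the enveloping algebra of $\gl_d$, generated by the matrix units
$E_{ij}$, and let $\UU_0$ be its subalgebra of weight $0$. Let $H_\lambda$ be
the (absolutely) irreducible $\gl_d$-module of highest weight $\lambda$. We use
three classical facts.
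\begin{itemize}
\item[(a)] Skew Howe duality \cite[Theorem 4.1.1]{Ho}:
$\Bw(V\otimes\kk^d)\cong\bigoplus_\lambda L_\lambda V\otimes H_\lambda$, summed
over the partitions with at most $d$ parts.
\item[(b)] Branching \cite[Theorem 8.1.1]{GW}: as a $\gl_{d-1}$-module,
$H_\lambda$ is the direct sum of the $H_\alpha$ with
$\lambda_i\ge\alpha_i\ge\lambda_{i+1}$ for all $i<d$.
\item[(c)] The Capelli determinant \cite[Theorem 7.1.1]{Mo}: the polynomial
\[
C_d(x)=\sum_{\sigma\in\Sigma_d}\sgn(\sigma)\prod_{j=1}^d
\bigl(E_{\sigma(j),j}+(x-j+1)\delta_{\sigma(j),j}\bigr),
\]
with the factors in the order $j=1,\dots,d$, has central coefficients and acts
on $H_\lambda$ by $p_\lambda(x)=\prod_{j=1}^d(x+\lambda_j-j+1)$.
\end{itemize}
Note that $p_\lambda$ determines $\lambda$.

The subspace of $\gl_d$-weight $(t,\dots,t)$ in $\Bw(V\otimes\kk^d)$ is
$T_d(V)$, so $\UU_0$ acts on $T_d(V)$. By (a), $M_\lambda$ is the space of that
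weight in $H_\lambda$. As $\UU$ maps onto $\End H_\lambda$, the algebra $\UU_0$
maps onto $\End M_\lambda$. Let $y\mapsto y^\tr$ be the antiautomorphism of
$\UU$ with $E_{ij}^\tr=E_{ji}$. It gives the adjoint with respect to
$(\,,\,)$.

Let $\BB\subseteq\UU_0$ be the subalgebra generated by those monomials of weight
$0$ in the $E_{ij}$ in which at least one of the indices $1,\dots,d$ is missing.

\begin{lemma}\label{bound}
The multiplicity of $(\gamma|\lambda)$ in $(S_t)_d/(S_t)_1(J_t)_{d-1}$ is at
most $\dim\Hom_\BB(M_\gamma,M_\lambda)$.
\end{lemma}

\begin{proof}
For $y\in\UU_0$, $v\in T_d(V)$ and $w\in T_d(W)$ we have
\begin{equation}\label{exchange}
[yv|w]-[v|y^\tr w]\in J_t
\end{equation}
by \eqref{value}, because the map induced by $Y:W\to V$ commutes with $\gl_d$.
Suppose that $y$ is a monomial that misses the index $i$. Then $y$ and $y^\tr$
act only on the other $d-1$ tensor factors. For basis tensors $v$ and $w$, the
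element \eqref{exchange} is therefore the variable $[I_i|K_i]$ times a relation
of the same kind in degree $d-1$. The $y$ for which \eqref{exchange} always lies
in $(S_t)_1(J_t)_{d-1}$ form a subalgebra, so they include all of $\BB$.

The highest weight vectors of bi-shape $(\gamma|\lambda)$ in the quotient are
images of elements of $M_\gamma\otimes M_\lambda$. So the multiplicity is at
most the dimension of the space of bilinear forms $\beta$ on
$M_\gamma\times M_\lambda$ with $\beta(yv,w)=\beta(v,y^\tr w)$ for all
$y\in\BB$. Since $M_\lambda$ has a rational basis, $(\,,\,)$ is nondegenerate on
it, and we can write $\beta(v,w)=(\phi v,w)$. The condition on $\beta$ says that
$\phi$ is $\BB$-linear.
\end{proof}

\subsection{The spaces $M_\lambda$ as $\BB$-modules}

For $\mathfrak{sl}_3$, Millson and Toledano Laredo \cite{MTL} proved that the
Cartan subalgebra, the Casimir operators of the root subalgebras and the center
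generate $\UU_0$. The next lemma extends this to all $d$, with $\BB$ in place of
the first two.

\begin{lemma}\label{cycles}
One has $C_d(x)-C_d(0)\in\BB[x]$, and $\UU_0$ is generated by $\BB$ and
$C_d(0)$. Consequently $\BB$ maps onto $\End M_\lambda$.
\end{lemma}

\begin{proof}
View $E_{ij}$ as an arrow from $i$ to $j$. A monomial has weight $0$ if and only
if every index is left as often as it is entered. If such a monomial has degree
$<d$, it misses an index and lies in $\BB$. This proves the first claim.

The arrows of a monomial of weight $0$ split into cycles
\[
z(i_1,\dots,i_r)=E_{i_1i_2}E_{i_2i_3}\cdots E_{i_ri_1},\qquad
i_1,\dots,i_r\text{ distinct},
\]
and reordering the factors only adds monomials of weight $0$ and lower degree.
By induction one gets the well-known fact that the cycles generate $\UU_0$.
Those of length $<d$ lie in $\BB$.

Now we work modulo the vector space $\BB$. A cycle of length $d$ does not change
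under rotation of its indices, since this only reorders its factors. Nor does it
change when its first two indices are exchanged, because
\[
z(1,3,\dots,d,2)-z(1,2,\dots,d)=\bigl[z(1,2),\,z(2,3,\dots,d)\bigr]\in\BB,
\]
and likewise for any other labeling. (Here we use $d\ge3$.) So all cycles of
length $d$ are congruent to $z=z(1,\dots,d)$. In $C_d(0)$, the terms of degree
$<d$ and the terms whose permutation is not a $d$-cycle lie in $\BB$. Hence
\[
C_d(0)\equiv(-1)^{d-1}(d-1)!\,z,
\]
and the second claim follows. The last one holds because $C_d(0)$ acts on
$M_\lambda$ by a scalar.
\end{proof}

To compare different shapes we need one explicit predecessor. For a
$(t,d)$-admissible $\lambda$ there is a $k<d$ with
$\lambda_k\ge t\ge\lambda_{k+1}$, and for every such $k$
\begin{equation}\label{merge}
(\lambda_1,\dots,\lambda_{k-1},\ \lambda_k+\lambda_{k+1}-t,\
\lambda_{k+2},\dots,\lambda_d)
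\end{equation}
is a predecessor of $\lambda$. In particular, by \eqref{pieri} and induction,
$M_\lambda\ne0$ for every admissible $\lambda$.

\begin{lemma}\label{separate}
Let $\gamma\ne\lambda$ be $(t,d)$-admissible, and suppose that
$M_\gamma\cong M_\lambda$ as $\BB$-modules. Then $d=3$ and
$\{\gamma,\lambda\}=\{\gamma_{a,b},\lambda_{a,b}\}$ for some $1\le a\le b$ with
$a+b\le t$.
\end{lemma}

\begin{proof}
The coefficients of $C_{d-1}(x)$ lie in $\BB$. By (b) and (c), the eigenvalues
of $C_{d-1}(x)$ on $M_\lambda$ are the polynomials $p_\alpha(x)$, where $\alpha$
runs through the predecessors of $\lambda$. So $\gamma$ and $\lambda$ have the
same predecessors.

Let $d=3$. Every $(t,3)$-admissible partition has one of the two forms in
\eqref{pred}, according as its second part is $\le t$ or $\ge t$, and its
predecessors determine $a$ and $b$. The two forms are distinct partitions only
if $a\ge1$ and $a+b\le t$. This is the claim.

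Let $d\ge4$, and choose a common predecessor $\alpha$. If $\alpha_2\ge t$, then
$\lambda_2\ge t$, and we can take $k\ge2$ in \eqref{merge}. So $\lambda_1$ is
the largest first part of a predecessor of $\lambda$. The same applies to
$\gamma$, whence $\gamma_1=\lambda_1$. If $\alpha_2\le t$, then
$\lambda_{d-1}\le\lambda_3\le t$, and we can take $k\le d-2$. So $\lambda_d$ is
the smallest $(d-1)$-st part of a predecessor, whence $\gamma_d=\lambda_d$. In
both cases $p_\gamma$ and $p_\lambda$ have a common root. But
$p_\gamma-p_\lambda$ is constant by the first claim of Lemma \ref{cycles}.
Therefore $p_\gamma=p_\lambda$ and $\gamma=\lambda$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Proposition \ref{quadrics} covers the degrees $\le2$. Let $d\ge3$. By Lemma
\ref{cycles} the $\BB$-modules $M_\lambda$ are absolutely irreducible. Lemmas
\ref{bound} and \ref{separate} then show that $(S_t)_d/(S_t)_1(J_t)_{d-1}$ is
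multiplicity free, and that its bi-shapes are of the form $(\lambda|\lambda)$
or, if $d=3$, of the form $(\gamma_{a,b}|\lambda_{a,b})$ or
$(\lambda_{a,b}|\gamma_{a,b})$.

Each $(\lambda|\lambda)$ that occurs survives in $S_t/J_t$ by Lemma
\ref{test}(ii). So it does not occur in $(J_t)_d/(S_t)_1(J_t)_{d-1}$. The other
bi-shapes do occur there whenever the corresponding modules are nonzero, by
Theorem \ref{main} and its mirror image.
\end{proof}

\end{document}
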